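\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bb{{\mathbf b}}\def\bff{{\mathbf f}}\def\bh{{\mathbf h}}
\def\bu{{\mathbf u}}\def\bx{{\mathbf x}}\def\by{{\mathbf y}}
\def\bz{{\mathbf z}}
\def\uy{\underline{\mathbf y}}\def\uh{\underline{\mathbf h}}
\def\bbet{{\boldsymbol\beta}}\def\bgam{{\boldsymbol\gamma}}
\def\btet{{\boldsymbol\theta}}\def\bxi{{\boldsymbol\xi}}
\def\calA{{\mathcal A}}\def\calB{{\mathcal B}}\def\calC{{\mathcal C}}
\def\calD{{\mathcal D}}\def\calG{{\mathcal G}}\def\calH{{\mathcal H}}
\def\calK{{\mathcal K}}\def\calP{{\mathcal P}}\def\calV{{\mathcal V}}
\def\calX{{\mathcal X}}\def\calY{{\mathcal Y}}\def\calZ{{\mathcal Z}}
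\def\CC{{\mathbb C}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\frM{{\mathfrak M}}\def\frm{{\mathfrak m}}
\def\frS{{\mathfrak S}}\def\frJ{{\mathfrak J}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\dd{\,{\rm d}}
\DeclareMathOperator{\rk}{rank}

\title[Sums of powers of linear forms]{The Hasse principle for sums of powers of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a non-singular integral form of degree $d$ in $n$ variables which is a sum of $R$ powers of complex linear forms. We obtain the Hardy--Littlewood formula for the zeros of $F$, and with it the Hasse principle and weak approximation, as soon as $n^2\ge 32d^3R\log^2(dR)$. Thus a number of variables polynomial in $d$ suffices even when $R$ is as large as $n^{2-\delta}$. The proof rests on a Vinogradov mean value theorem in which the number of summands is governed by the number of equations per dimension. The method extends to singular forms and tolerates arbitrary terms of small degree.
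\end{abstract}
\maketitle

\section{Introduction}

The number of variables that the circle method needs in order to count the zeros of a form depends, at present, very strongly on the shape of the form. It is polynomial in the degree when the variables separate, and exponential in general. This paper concerns the ground between these two extremes.

Let $P\in\Z[x_1,\dots,x_n]$ have degree $d\ge3$, fix a box $\calB\subseteq[-1,1]^n$, and denote by $N_P(X)$ the number of integer zeros of $P$ in $X\calB$. If $n$ is large and $P$ is not too singular, one expects that
\begin{equation}\label{1.1}
N_P(X)=X^{n-d}\big(\calC_P+O(X^{-\nu})\big)
\end{equation}
for some $\nu>0$, where $\calC_P$ is the product of the local densities. For a form $F$ we write $\rho(F)$ for the codimension of the complex affine variety $\nabla F=\mathbf 0$. Thus $F$ is non-singular precisely when $\rho(F)$ equals the number of variables.

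Birch \cite{Bir} proved \eqref{1.1} for all forms with $\rho(F)>(d-1)2^d$. For a smoothly weighted count, Browning and Prendiville \cite{BrP} lowered the factor $d-1$ to $d-\frac12\sqrt d$, and Diao and Wurzinger \cite{DW} have recently shown that it is enough to have
\begin{equation}\label{1.2}
\rho(F)\ge 2^{d+1}-3.
\end{equation}
Over $\mathbb F_q(t)$, with $q$ large and the characteristic exceeding $d$, Hase-Liu \cite{HL} needs only quadratically many variables. Over $\Q$, polynomial bounds have relied on additive structure. Diagonal forms can be handled when $n>d(d+1)$, by the work of Bourgain, Demeter and Guth \cite{BDG} and Wooley \cite{W19} on Vinogradov's mean value theorem. There are also polynomial bounds for sums of forms in small disjoint sets of variables (see \cite{BP21,PPW,TJ}).

A classical way to measure the distance of a form $F$ from being diagonal is to write
\begin{equation}\label{1.3}
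F(\bx)=\ell_1(\bx)^d+\dots+\ell_R(\bx)^d
\end{equation}
with complex linear forms $\ell_i$. This is always possible, and the least admissible $R$ is the \emph{Waring rank} of $F$. A non-singular form has $R\ge n$. When the $\ell_i$ are proportional to rational forms, the equation $F=0$ amounts to one diagonal equation in $R$ variables together with $R-n$ linear equations. Br\"udern and Robert \cite{BR} studied the case of one linear equation, and Brandes and Parsell \cite{BP17} allow several. Such arguments use moments of one-dimensional Weyl sums and are subject to the square root barrier. They need $R$ to exceed twice the total degree $d+R-n$, and so they stop short of $R=2n$. For a general form \eqref{1.3} with $R\ge2n$ we know of no earlier result better than \eqref{1.2}.

We show that a polynomial bound persists until the rank is almost $n^2$, and that no rationality assumption on the $\ell_i$ is needed.

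\begin{theorem}\label{T1.1}
Let $F\in\Z[x_1,\dots,x_n]$ be a non-singular form of degree $d\ge3$ and of Waring rank at most $R$. Suppose that
\[
n^2\ge 32d^3R\log^2(dR).
\]
Then $N_F(X)$ satisfies \eqref{1.1} with $\nu=1/4$. Moreover, the projective hypersurface $F=0$ satisfies the Hasse principle and weak approximation.
\end{theorem}

In particular, if $R\le n^{2-\delta}$ for a fixed $\delta\in(0,1]$, it suffices to have $n\ge C_\delta(d^3\log^2d)^{1/\delta}$. The case $R=n$ consists of the twists of the Fermat form. We have not optimised the constants, as our interest lies in large degrees. For linear slices of diagonal hypersurfaces the theorem reads as follows.

\begin{corollary}\label{C1.2}
Let $d\ge3$ and $a_1,\dots,a_R\in\Z$. Suppose that the restriction of $a_1z_1^d+\dots+a_Rz_R^d$ to a sublattice of $\Z^R$ of rank
\[
n\ge 6d^{3/2}R^{1/2}\log(dR)
\]
is non-singular. Then this restriction satisfies the conclusions of Theorem~$\ref{T1.1}$.
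\end{corollary}

So the slice may have dimension little more than $\sqrt R$, where the square root barrier asks for more than $R/2$.

The Waring rank enters only through a cruder invariant. Let $\calD(F)$ be the $\Q$-vector space spanned by $F$ and its partial derivatives of all orders. Its dimension is the sum of the ranks of the catalecticant matrices of $F$, so the hypothesis on it below can be checked by linear algebra.

\begin{theorem}\label{T1.3}
Let $F\in\Z[x_1,\dots,x_n]$ be a form of degree $d\ge3$ with $\dim\calD(F)\le W$. If
\[
\rho(F)^2\ge32d^2W\log^2W,
\]
then $N_F(X)$ satisfies \eqref{1.1} with $\nu=1/4$.
\end{theorem}

A generic form of degree $d\ge4$ has $\dim\calD(F)>n^2/2$. Theorem~\ref{T1.3} therefore does not give a polynomial bound for all non-singular forms, and that problem remains open. We can, however, allow completely arbitrary terms, provided that they have small degree in some block of the variables. Call a non-zero finite-dimensional space of rational polynomials \emph{invariant} if it is spanned by forms and closed under partial differentiation. The space $\calD(F)$ is an example. All our results are consequences of the next one.

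\begin{theorem}\label{T1.4}
Let $P\in\Z[x_1,\dots,x_n]$ have degree $d\ge3$, let $1\le m\le n$ and $0\le j\le d-1$, and let $\calV\subseteq\Q[x_1,\dots,x_m]$ be an invariant space of dimension at most $W$. Suppose that every coefficient of $P$, regarded as a polynomial in $x_{m+1},\dots,x_n$, is the sum of an element of $\calV$ and a polynomial of degree less than $j$. Let $F$ be the part of degree $d$ of $P(x_1,\dots,x_m,0,\dots,0)$, and assume that $F\ne0$ and
\begin{equation}\label{1.4}
\rho(F)^2\ge 2^{2j+5}d^2W\log^2(2^jW).
\end{equation}
Then \eqref{1.1} holds with $\nu=1/4$. One has $\calC_P>0$ if $P$ has a non-singular zero in $\Z_p^n$ for every prime $p$ and the leading form of $P$ has a non-singular zero in the interior of $\calB$.
\end{theorem}

Here a polynomial of negative degree is zero. The price of the unstructured terms is exponential in their own degree only, as the following special case shows.

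\begin{corollary}\label{C1.5}
Let $F\in\Z[x_1,\dots,x_n]$ be a non-singular form of degree $d\ge3$ and of Waring rank at most $R$, and let $G\in\Z[x_1,\dots,x_n]$ be any polynomial of degree less than $j$, where $0\le j\le d-1$. Then $N_{F+G}(X)$ satisfies \eqref{1.1} whenever
\[
n^2\ge2^{2j+5}d^3R\log^2(2^jdR).
\]
\end{corollary}

We describe the argument in the setting of Theorem~\ref{T1.1}. For every $\bx$, the polynomial
\[
F(\bx+\by)=\sum_{i=1}^R\sum_{t=0}^d\binom dt\ell_i(\bx)^{d-t}\ell_i(\by)^t
\]
in $\by$ lies in the space $\calD(F)$, whose dimension $W$ is at most $dR$. Suppose that we have a good bound for the $2s$-th moment of the exponential sum attached to a basis of this space. As $\bx$ runs over a box of side $X$, the coefficients of $\alpha F(\bx+\by)$ give about $X^n$ well-spaced points when $\alpha$ is on the minor arcs. The large sieve then saves a factor $X^{n/(2s)}$ in the Weyl sum of $F$, and the circle method requires a saving of $X^d$. The mean value theorem of Parsell, Prendiville and Wooley \cite[Theorem~2.1]{PPW} applies to every invariant space, but it asks for $s$ of size $dW$. Since $W>n$, this saves less than $X$, however large $n$ may be.

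Each summand in the mean value carries $n$ variables, so one may hope that $s$ of size $dW/n$ is enough. This is false in general, because solutions can accumulate on a subspace on which many elements of $\calD(F)$ vanish. We show that, up to logarithms and a small loss in the exponent, rational subspaces of this kind are the only obstruction. We then remove the obstruction by restricting $\by$, but not $\bx$, to a suitable subspace of dimension at least $n/2$. The exponent that we save is then roughly $n^2/(dW)$.

Several ingredients are familiar. The $p$-adic iteration in Section~\ref{S3} goes back to Linnik \cite{Lin}, and in several variables to Arkhipov, Chubarikov and Karatsuba \cite{ACK}. Our stability condition resembles the Brascamp--Lieb condition \cite{BCCT}. For monomial systems, Guo and Zhang \cite{GZ} and Guo and Zorin-Kranich \cite{GZK} verify that condition by degeneration arguments akin to the one in Lemma~\ref{L2.2}, and obtain sharp mean value estimates. The passage from mean values to Weyl sums is classical \cite[Chapter~5]{V}, and Brandes and Parsell \cite[Section~2]{BP21} carry it out for the space spanned by the derivatives of a polynomial. The device of differencing away a general polynomial of low degree before applying such a bound is taken from \cite[Section~5]{BP21}.

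\textbf{Plan of the paper.}
Section~\ref{S2} introduces stability and counts the integer points at which the relevant Jacobians lose rank. This count yields the mean value theorem in Section~\ref{S3}, and from it the Weyl estimate in Section~\ref{S4}. Section~\ref{S5} contains the circle method argument for Theorem~\ref{T1.4}, and the other statements are deduced in Section~\ref{S6}.

\textbf{Notation.}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The maximum norm of a vector is $|\bx|$, boxes have sides parallel to the axes, and $\oint$ is the integral over a unit cube. Statements involving $\eps$ hold for each $\eps>0$. We always have $X\ge1$. Implied constants may depend on $\eps$ and on the fixed data, such as $P$, $F$, $\calV$, $\calB$ and the numerical parameters attached to them, but on nothing else.

\section{Stable spaces and their Jacobians}\label{S2}

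In this section and the next, $\calV\subseteq\Q[y_1,\dots,y_m]$ is an invariant space whose elements have degree at most $d$. It contains the constants, and by Taylor's formula it is preserved by rational translations. If $U$ is a subspace of $\Q^m$, the restrictions to $U$ of the elements of $\calV$ form a space $\calV|_U$, which is invariant in any linear coordinates on $U$. For $\mu\ge1$, we call $\calV$ \emph{$\mu$-stable} if
\begin{equation}\label{2.1}
\dim\calV-\dim\calV|_U\le\mu(m-\dim U)
\end{equation}
for every subspace $U$ of $\Q^m$. The left hand side is the dimension of the space of elements of $\calV$ that vanish on $U$.

\begin{lemma}\label{L2.1}
For every $\mu\ge1$ there is a subspace $U\subseteq\Q^m$ of codimension at most $\mu^{-1}\dim\calV$ for which $\calV|_U$ is $\mu$-stable.
\end{lemma}

\begin{proof}
Choose $U$ so as to maximise $\mu\dim U-\dim\calV|_U$. Comparison with the subspaces of $U$ gives the stability, and comparison with $\Q^m$ gives $\mu(m-\dim U)\le\dim\calV$.
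\end{proof}

Put $r=\dim\calV-1$, and assume that $r\ge1$. For each positive degree, choose a $\Z$-basis of the group of integral forms of that degree in $\calV$. Together these make up a column vector $\bff=(f_1,\dots,f_r)$, which we call an \emph{integral basis} of $\calV$. Write
\[
d_i=\deg f_i,\qquad K=d_1+\dots+d_r,
\]
and let $\calV_+$ be the span of $f_1,\dots,f_r$. For $\bxi\in\Z^m$, the homogeneous parts of $f_i(\by-\bxi)$ are integral and lie in $\calV$. Hence
\begin{equation}\label{2.2}
\bff(\by-\bxi)=C_{\bxi}\,\bff(\by)+\bff(-\bxi)
\end{equation}
for an integer matrix $C_{\bxi}$, whose inverse $C_{-\bxi}$ is also integral. We denote the $r\times m$ Jacobian matrix of $\bff$ by $D\bff$.

The next lemma turns stability, which concerns linear subspaces only, into a bound for the number of integer points on certain degeneracy loci.

\begin{lemma}\label{L2.2}
Suppose that $\calV$ is $\mu$-stable. Let $\calG\subseteq\calV_+$ be a subspace of dimension $\delta$, and let $t\ge0$ be an integer. Then the number of $\by\in\Z^m$ with
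\[
|\by|\le X\qquad\text{and}\qquad\dim\{\nabla g(\by):g\in\calG\}\le t
\]
is $O(X^{m+t-\lceil\delta/\mu\rceil})$, uniformly in $\calG$.
\end{lemma}

\begin{proof}
We may assume that $\delta\ge1$. To obtain uniformity we treat all $\calG$ at once. Let $\calZ$ be the variety of pairs $(A,\by)$, with $A$ a $\delta\times r$ matrix, for which $\rk(A\,D\bff(\by))\le t$. It is defined over $\Q$, as are the maps
\[
\pi(A,\by)=A\qquad\text{and}\qquad\Pi(A,\by)=(A,A\bff(\by)).
\]
On a dense open subset of $\calZ$ defined over $\Q$, the variety is smooth and the differentials of both maps have locally constant rank. We remove this subset and repeat with what is left. In this way $\calZ$ is partitioned into finitely many smooth, equidimensional, locally closed subvarieties $\calY$ defined over $\Q$, such that the differentials of $\pi|_{\calY}$ and $\Pi|_{\calY}$ have constant rank. By the constant rank theorem, the fibres of these restrictions are complex manifolds, and their tangent spaces are the kernels of the differentials.

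Now choose a rational matrix $A$ such that the entries of $A\bff$ form a basis of $\calG$. Fix one of the sets $\calY$ and put $Y=\{\by\in\CC^m:(A,\by)\in\calY\}$. We may suppose that $Y$ contains an integer point $\by_0$. Let $b$ be the dimension of $Y$. By B\'ezout's theorem the Zariski closure of $Y$ has degree $O(1)$, uniformly in $A$. The standard bound for integer points on a variety (see \cite[Lemma~3.1]{Bir}) shows that $Y$ contains $O(X^b)$ integer points with $|\by|\le X$. It therefore suffices to prove that
\begin{equation}\label{2.3}
\delta\le\mu(m-b+t).
\end{equation}

The set $Y'=\{\by\in Y:A\bff(\by)=A\bff(\by_0)\}$ is a fibre of $\Pi|_{\calY}$. Its tangent space $U$ at $\by_0$ is the intersection of the tangent space of $Y$ with the kernel of $A\,D\bff(\by_0)$. Hence $\dim U\ge b-t$, and $U$ is defined over $\Q$ because $(A,\by_0)$ is a rational point of $\calY$.

The polynomials $g(\by_0+\by)-g(\by_0)$ with $g\in\calG$ form a $\delta$-dimensional subspace $\calH$ of $\calV$, and they vanish on $Y'-\by_0$. For non-zero $\phi\in\calH$, let $\phi^\flat\in\calV$ be its non-zero homogeneous part of least degree. Every $\bu\in U$ is tangent to a holomorphic curve $\tau\mapsto\tau\bu+O(\tau^2)$ in $Y'-\by_0$. On substituting this curve into $\phi$ and extracting the coefficient of $\tau^{\deg\phi^\flat}$, we find that $\phi^\flat(\bu)=0$. The span of the forms $\phi^\flat$ is the graded space associated with the filtration of $\calH$ by order of vanishing at the origin, so it has dimension $\delta$. Thus a $\delta$-dimensional subspace of $\calV$ vanishes on $U$, and \eqref{2.3} follows from \eqref{2.1}.
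\end{proof}

The \emph{defect} of a $k$-tuple $\uy=(\by_1,\dots,\by_k)$ of points of $\Z^m$ is $r-\rk M(\uy)$, where $M(\uy)$ is the $r\times km$ matrix
\[
M(\uy)=\big(D\bff(\by_1)\ \cdots\ D\bff(\by_k)\big).
\]

\begin{lemma}\label{L2.3}
Suppose that $\calV$ is $\mu$-stable, and let $k\ge\mu\log r$ be a positive integer. Then for $0\le\delta\le r$ there are $O(X^{km-\delta})$ integral $k$-tuples $\uy$ with $|\uy|\le X$ and defect $\delta$.
\end{lemma}

\begin{proof}
For $0\le h\le k$, let $\calG_h$ be the space of $g\in\calV_+$ whose gradient vanishes at $\by_1,\dots,\by_h$, and put $\delta_h=\dim\calG_h$. Then $\delta_0=r$ and $\delta_k=\delta$. There are $O(1)$ possible sequences $(\delta_h)$, and we fix one. The space $\{\nabla g(\by_h):g\in\calG_{h-1}\}$ has dimension $\delta_{h-1}-\delta_h$. So when $\by_1,\dots,\by_{h-1}$ are given, Lemma~\ref{L2.2} and the trivial bound leave $O(X^{m-c_h})$ choices for $\by_h$, where
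\[
c_h=\max\{0,\ \lceil\delta_{h-1}/\mu\rceil-\delta_{h-1}+\delta_h\}.
\]
This definition gives $\delta_h\le(1-1/\mu)\delta_{h-1}+c_h$, whence
\[
\delta\le r(1-1/\mu)^k+\sum_{h=1}^kc_h<1+\sum_{h=1}^kc_h.
\]
As the $c_h$ are integers, their sum is at least $\delta$.
\end{proof}

\section{Mean values}\label{S3}

With $\bff$ as above and $s\ge0$ an integer, put
\[
g(\bbet)=\sum_{|\by|\le X}e(\bbet\cdot\bff(\by))\qquad\text{and}\qquad J_s(X)=\oint|g(\bbet)|^{2s}\dd\bbet.
\]

\begin{theorem}\label{T3.1}
Suppose that $\calV$ is $\mu$-stable. Let $k\ge\mu\log r$ be a positive integer, let $l\ge0$ be an integer, and put $s=kl$. Then
\[
J_s(X)\ll X^{2sm-K+\Delta},\qquad\text{where}\quad\Delta=K(1-1/d)^l.
\]
\end{theorem}

Some hypothesis of stability is unavoidable. If $K_U$ denotes the analogue of $K$ for $\calV|_U$, then Cauchy's inequality shows that the solutions with all variables in $U$ contribute $\gg X^{2s\dim U-K_U}$ to $J_s(X)$. Since $K-K_U\ge\dim\calV-\dim\calV|_U$, the bound $J_s(X)\ll X^{2sm-K+\eps}$ can hold only when $\calV$ is $2s$-stable.

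In the iterative step we keep the singular tuples. Those of defect $\delta$ are rarer by a factor $X^\delta$, and this pays for the $\delta$ congruences that they may fail to control.

\begin{lemma}\label{L3.2}
Let $\calV$ and $k$ be as in Theorem~$\ref{T3.1}$, let $s\ge0$ be an integer, and let $X$ be large. Then there is a prime $p$ with $\frac12X^{1/d}<p\le X^{1/d}$ for which
\[
J_{s+k}(X)\ll X^{2km}p^{2sm-K}J_s(2X/p).
\]
\end{lemma}

\begin{proof}
Let $\calP$ be a set of $dK$ primes in the stated interval. Their product is $\gg X^K$, while for $|\uy|\le X$ every minor of $M(\uy)$ is $O(X^{K-r})$. So for each such $\uy$ there is a prime $p\in\calP$ modulo which $M(\uy)$ has the same rank as over $\Q$. We assign one such prime to each $\uy$, and sort the tuples into $O(1)$ classes according to this prime and the defect. Then $g(\bbet)^k$ is the sum over the classes $\calA$ of
\[
G_{\calA}(\bbet)=\sum_{\uy\in\calA}e\big(\bbet\cdot(\bff(\by_1)+\dots+\bff(\by_k))\big).
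\]
Hence $J_{s+k}(X)\ll\oint|G_{\calA}|^2|g|^{2s}\dd\bbet$ for some class $\calA$. Let $p$ be its prime and $\delta$ its defect.

For $\bxi\in\{0,\dots,p-1\}^m$, let $g_{\bxi}$ be the part of the sum $g$ with $\by\equiv\bxi\pmod p$. H\"older's inequality gives $|g|^{2s}\le p^{(2s-1)m}\sum_{\bxi}|g_{\bxi}|^{2s}$, which is trivially true also for $s=0$. Thus for some $\bxi$ we have
\begin{equation}\label{3.1}
J_{s+k}(X)\ll p^{2sm}\oint|G_{\calA}(\bbet)|^2|g_{\bxi}(\bbet)|^{2s}\dd\bbet.
\end{equation}
Put $\Psi_i(\uy)=\sum_{h=1}^kf_i(\by_h-\bxi)$. By orthogonality and \eqref{2.2}, the integral in \eqref{3.1} is at most the number of solutions of
\[
\Psi_i(\uy)-\Psi_i(\uy')=p^{d_i}\sum_{h=1}^s\big(f_i(\bz_h)-f_i(\bz_h')\big)\qquad(1\le i\le r)
\]
with $\uy,\uy'\in\calA$ and $|\bz_h|,|\bz'_h|\le2X/p$. For given $\uy$ and $\uy'$, orthogonality and the triangle inequality show that there are at most $J_s(2X/p)$ choices for the other variables. By Lemma~\ref{L2.3} there are $O(X^{km-\delta})$ choices for $\uy'$. It remains to show that, for fixed $\uy'$, the congruences
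\begin{equation}\label{3.2}
\Psi_i(\uy)\equiv\Psi_i(\uy')\pmod{p^{d_i}}\qquad(1\le i\le r)
\end{equation}
have $O(X^{km+\delta}p^{-K})$ solutions $\uy\in\calA$.

The Jacobian matrix of $(\Psi_1,\dots,\Psi_r)$ is $C_{\bxi}M(\uy)$, which has rank $r-\delta$ modulo $p$ when $\uy\in\calA$. At the cost of a bounded factor, we may fix a set $I$ of $r-\delta$ rows and a set of $r-\delta$ coordinates of $\uy$, and count only those $\uy$ for which the corresponding minor is prime to $p$. We choose the other $km-r+\delta$ coordinates modulo $p^d$. We also choose the residues of $\Psi_i(\uy)$ modulo $p^d$ for $i\in I$, which by \eqref{3.2} can be done in $\prod_{i\in I}p^{d-d_i}$ ways. For a system with as many congruences as unknowns, modulo a power of $p$, the number of solutions with Jacobian prime to $p$ is at most the product of the degrees \cite[Theorem~1]{W96}. So the distinguished coordinates are now determined modulo $p^d$ up to $O(1)$ possibilities. The number of classes of $\uy$ modulo $p^d$ is therefore
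\[
\ll p^{dkm-\sum_{i\in I}d_i}\le p^{dkm-K+d\delta}.
\]
Since $p^d\le X$, each class contains $O((X/p^d)^{km})$ tuples, and $p^{d\delta}\le X^\delta$. This gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T3.1}$]
The case $l=0$ states that $J_0(X)\ll1$. If the theorem holds for $l$, then for large $X$ Lemma~\ref{L3.2} gives
\[
J_{s+k}(X)\ll X^{2km}p^{2sm-K}(X/p)^{2sm-K+\Delta}\ll X^{2(s+k)m-K+\Delta(1-1/d)}.
\]
For bounded $X$ this is trivial, so the theorem holds for $l+1$.
\end{proof}

\section{Weyl estimates}\label{S4}

Let $d\ge3$, and let $\calV\subseteq\Q[x_1,\dots,x_m]$ be an invariant space of dimension at most $W$ whose elements have degree at most $d$. We no longer assume any stability. Write $\calV_\R$ for the real span of $\calV$. Let $F\in\calV$ be an integral form of degree $d$, and let $\rho$ be an integer with $1\le\rho\le\rho(F)$. The first derivatives of $F$ span a space of dimension at least $\rho$, and $F$ has non-zero derivatives of every degree up to $d$. Therefore
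\begin{equation}\label{4.1}
W\ge\max\{\rho,d+1\}.
\end{equation}
Throughout this section we suppose that $|\alpha-a/q|\le q^{-2}$ with $q\ge1$ and $(a,q)=1$, and we put
\[
\Theta=\frac1q+\frac1X+\frac q{X^d}\qquad\text{and}\qquad\kappa_j=\frac{\rho^2}{2^{2j+4}dW\log^2(2^jW)}.
\]

\begin{theorem}\label{T4.1}
Let $0\le j\le d-1$. Suppose that $\psi$ is the sum of an element of $\calV_\R$ and a real polynomial of degree less than $j$, and that its part of degree $d$ is $\alpha F$. Then, uniformly in $\psi$ and in boxes $\calK\subseteq[-X,X]^m$, one has
\[
\sum_{\bx\in\calK\cap\Z^m}e(\psi(\bx))\ll X^{m+\eps}\big(X^{2d/\rho}\Theta\big)^{\kappa_j}.
\]
\end{theorem}

We first treat the case $j=0$ with a more general cut-off. A finitely supported function $w$ on $\Z^m$ can be written as $w(\bx)=\int e(\btet\cdot\bx)\dd\lambda(\btet)$ for a unique complex measure $\lambda$ on $(\R/\Z)^m$. We denote the total variation of $\lambda$ by $\|w\|_*$. Clearly $|w(\bx)|\le\|w\|_*$.

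\begin{lemma}\label{L4.2}
Suppose that $\psi\in\calV_\R$ has $\alpha F$ as its part of degree $d$, and that $w$ is supported on $|\bx|\le2X$. Then, uniformly in $\psi$ and $w$, one has
\[
\sum_{\bx\in\Z^m}w(\bx)e(\psi(\bx))\ll\|w\|_*X^m\big(X^{2d/\rho}\Theta\big)^{\kappa_0}.
\]
\end{lemma}

\begin{proof}
Denote the sum by $S$. We may assume that $X^{2d/\rho}\Theta\le1$, since otherwise the trivial bound suffices. Lemma~\ref{L2.1} with $\mu=2W/\rho$ provides a subspace of dimension $u\ge m-\rho/2$. Let $L$ be an integral $m\times u$ matrix whose columns form a basis of it. The space $\{f(L\by):f\in\calV\}$ is then $\mu$-stable, and we use $\bff$, $r$, $d_i$, $K$ and $J_s$ for the objects attached to this space. Note that $r<W$ and $K\le dW$.

The $m$ components of $(\nabla F)(L\by)$ are forms of degree $d-1$ in this space, and their common zero set in $\CC^u$ has dimension at most $m-\rho$. Hence the dimension $v$ of their span satisfies
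\begin{equation}\label{4.2}
v\ge u-(m-\rho)\ge\rho/2.
\end{equation}
In particular $r\ge1$. Write
\[
\bx\cdot(\nabla F)(L\by)=\sum_{i:\,d_i=d-1}c_i(\bx)f_i(\by).
\]
The $c_i$ are integral linear forms, and $v$ of them are linearly independent. Since $\calV_\R$ is preserved by translations, we also have
\[
\psi(\bx+L\by)=\psi(\bx)+\bgam(\bx)\cdot\bff(\by)
\]
for some $\bgam(\bx)\in\R^r$. Comparing the terms of degree $d-1$ in $\by$, we see that
\begin{equation}\label{4.3}
\gamma_i(\bx)=\alpha c_i(\bx)+\gamma_i(\mathbf 0)\qquad\text{when }d_i=d-1.
\end{equation}

Let $\calX$ be the set of integer points with $|\bx|\le CX$, where $C$ is large in terms of $L$. For every $\by\in\Z^u$ with $|\by|\le X$ we have
\[
S=\sum_{\bx\in\calX}w(\bx+L\by)e(\psi(\bx+L\by)).
\]
We average over $\by$ and insert the Fourier expansion of $w$. It follows that for some $\btet$ one has
\begin{equation}\label{4.4}
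S\ll\|w\|_*X^{-u}\sum_{\bx\in\calX}|\widetilde g(\bgam(\bx))|,\qquad\text{where}\quad
\widetilde g(\bbet)=\sum_{|\by|\le X}e(\bbet\cdot\bff(\by)+\btet\cdot L\by).
\end{equation}

Call $\bx,\bx'\in\calX$ \emph{close} if $\|\gamma_i(\bx)-\gamma_i(\bx')\|\le X^{-d_i}$ for all $i$. By \eqref{4.3}, each of the integers $t=c_i(\bx-\bx')$ then satisfies $t\ll X$ and $\|\alpha t\|\le X^{1-d}$. Splitting the range of $t$ into intervals of length $q$, we find that the number of such $t$ is
\[
\ll(X/q+1)(qX^{1-d}+1)\ll X\Theta.
\]
The values of $v$ independent linear forms determine $\bx-\bx'$ up to $O(X^{m-v})$ possibilities. By \eqref{4.2}, each point is therefore close to $O(X^m\Theta^{\rho/2})$ points, itself included. A greedy colouring splits $\calX$ into $O(X^m\Theta^{\rho/2})$ sets $\calX'$, none of which contains two distinct close points.

Now take
\[
k=\lceil\mu\log W\rceil,\qquad l=\lceil d\log W\rceil\qquad\text{and}\qquad s=kl.
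\]
The exponent in Theorem~\ref{T3.1} then satisfies $\Delta\le K/W\le d$. The trigonometric polynomial $\widetilde g(\bbet)^s$ has degree $O(X^{d_i})$ in $\beta_i$. So for each $\calX'$, the multidimensional large sieve \cite[Lemma~5.3]{V} yields
\[
\sum_{\bx\in\calX'}|\widetilde g(\bgam(\bx))|^{2s}\ll X^K\oint|\widetilde g(\bbet)|^{2s}\dd\bbet\le X^KJ_s(X)\ll X^{2su+d}.
\]
We sum over the sets $\calX'$ and apply H\"older's inequality in \eqref{4.4}. This gives
\[
S\ll\|w\|_*X^m\big(X^d\Theta^{\rho/2}\big)^{1/(2s)}=\|w\|_*X^m\big(X^{2d/\rho}\Theta\big)^{\rho/(4s)}.
\]
Finally, \eqref{4.1} shows that $\mu\log W\ge2$ and $d\log W\ge3$. Hence $k\le\frac32\mu\log W$ and $l\le\frac43d\log W$, so that $s\le4dW\rho^{-1}\log^2W$. Thus $\rho/(4s)\ge\kappa_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T4.1}$]
Let $S$ be the sum in question, and let $\chi$ be the indicator function of $\calK\cap\Z^m$. The usual bound for the Dirichlet kernel gives $\|\chi\|_*\ll X^\eps$, so the case $j=0$ is contained in Lemma~\ref{L4.2}.

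Suppose that $j\ge1$. For $\uh=(\bh_1,\dots,\bh_j)$ and $\omega\in\{0,1\}^j$, write $\bx_\omega=\bx+\omega_1\bh_1+\dots+\omega_j\bh_j$. For a polynomial $\phi$ put
\[
\phi^\square(\bx,\uh)=\sum_\omega(-1)^{j-\omega_1-\dots-\omega_j}\phi(\bx_\omega),
\]
and let $w(\bx,\uh)=\prod_\omega\chi(\bx_\omega)$. After $j$ Weyl differencing steps, as in \cite[Lemma~2.3]{V}, we have
\begin{equation}\label{4.5}
|S|^{2^j}\ll X^{(2^j-j-1)m}\Big|\sum_{\bx,\uh}w(\bx,\uh)e(\psi^\square(\bx,\uh))\Big|.
\end{equation}
The function $w$ is supported on $|(\bx,\uh)|\le2X$, and on expanding each factor we see that $\|w\|_*\le\|\chi\|_*^{2^j}\ll X^\eps$.

The polynomials $f(\bx_\omega)$, with $f\in\calV$ and $\omega\in\{0,1\}^j$, span an invariant space of dimension at most $2^jW$ in $(j+1)m$ variables. Since $\phi^\square=0$ when $\deg\phi<j$, the polynomial $\psi^\square$ lies in the real span of this space. Its part of degree $d$ is $\alpha F^\square$.

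On the subspace $\bh_1=\dots=\bh_j=\bx$, the gradient of $F^\square$ with respect to $\bx$ equals $c\nabla F(\bx)$, where $c$ is the $j$-th forward difference of $t^{d-1}$ at $t=1$. As $j\le d-1$, we have $c>0$. So the cone $\nabla F^\square=\mathbf 0$ meets a subspace of codimension $jm$ in a set of dimension at most $m-\rho$, and it follows that $\rho(F^\square)\ge\rho$. We may therefore apply Lemma~\ref{L4.2} to the sum in \eqref{4.5}, with $(j+1)m$ and $2^jW$ in place of $m$ and $W$. We obtain
\[
|S|^{2^j}\ll X^{2^jm+\eps}\big(X^{2d/\rho}\Theta\big)^{2^j\kappa_j},
\]
as required.
\end{proof}

\section{The circle method: Minor and major arcs}\label{S5}

We now prove Theorem~\ref{T1.4}. We may replace $\calV$ by its subspace of elements of degree at most $d$. Since $j\le d-1$, we have $F\in\calV$, and Section~\ref{S4} applies with $\rho=\rho(F)$. The hypothesis \eqref{1.4} says that $\kappa_j\ge2d$. Together with \eqref{4.1} it also gives $\rho\ge32d^2$, so that $2d/\rho\le1/48$.

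For every $\bz\in\Z^{n-m}$, the polynomial $\alpha P(\,\cdot\,,\bz)$ satisfies the hypotheses of Theorem~\ref{T4.1}. In view of the trivial bound, we may lower the exponent $\kappa_j$ in that theorem to $2d$. Summing over $\bz$, we deduce that for every box $\calK\subseteq[-X,X]^n$ one has
\begin{equation}\label{5.1}
\sum_{\bx\in\calK\cap\Z^n}e(\alpha P(\bx))\ll X^{n+d/20}\Big(\frac1q+\frac1X+\frac q{X^d}\Big)^{2d}
\end{equation}
whenever $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$. As $\calV$ is spanned by forms, the leading form $P_d$ of $P$ satisfies the same hypotheses as $P$. Hence \eqref{5.1} holds also for $P_d$.

Put
\[
T(\alpha)=\sum_{\bx\in X\calB\cap\Z^n}e(\alpha P(\bx)),\qquad\text{so that}\qquad N_P(X)=\oint T(\alpha)\dd\alpha.
\]
Let $\frM(Q)$ be the set of $\alpha\in\R/\Z$ with $\|q\alpha\|\le QX^{-d}$ for some positive integer $q\le Q$, and let $\frm(Q)$ be its complement. The measure of $\frM(Q)$ is $O(Q^2X^{-d})$. We set $Q_0=X^{1/4}$.

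\begin{lemma}\label{L5.1}
One has
\[
\int_{\frm(Q_0)}|T(\alpha)|\dd\alpha\ll X^{n-d-1/2}.
\]
\end{lemma}

\begin{proof}
Let $1\le Q\le X$ and $\alpha\in\frm(Q)$. Dirichlet's theorem provides coprime $a$ and $q$ with $q\le X^d/Q$ and $|q\alpha-a|\le QX^{-d}$, and necessarily $q>Q$. So \eqref{5.1} gives $T(\alpha)\ll X^{n+d/20}Q^{-2d}$. We cover $\frm(Q_0)$ by $\frm(X)$ and the sets $\frM(2Q)\cap\frm(Q)$ with $Q=2^iQ_0\le X$ and $i\ge0$. The integral is then
\[
\ll X^{n+d/20-2d}+X^{n-d+d/20}Q_0^{2-2d},
\]
which is acceptable because $d\ge3$.
\end{proof}

For the major arcs, define
\[
S(q,a)=q^{-n}\sum_{\bx\bmod q}e(aP(\bx)/q)\qquad\text{and}\qquad I(\gamma)=\int_{\calB}e(\gamma P_d(\bx))\dd\bx.
\]
On $X\calB$, the function $\gamma X^{-d}P$ has gradient $O(|\gamma|/X)$ and differs from $\gamma X^{-d}P_d$ by $O(|\gamma|/X)$. We sort the points into classes modulo $q$ and compare each sum with an integral. For $q\le X$ this gives
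\begin{equation}\label{5.2}
T(a/q+\gamma X^{-d})=X^nS(q,a)I(\gamma)+O\big(X^{n-1}q(1+|\gamma|)\big).
\end{equation}

\begin{lemma}\label{L5.2}
One has $S(q,a)\ll q^{-5}$ when $(a,q)=1$, and $I(\gamma)\ll(1+|\gamma|)^{-4}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{5.1} with $X=q$, $\calK=[1,q]^n$ and $\alpha=a/q$, since $2d-d/20\ge5$.

For the second we may assume that $|\gamma|\ge2$. Take $X=|\gamma|^5$ and $\alpha=\gamma X^{-d}$. With $q=\lfloor X^d/|\gamma|\rfloor$ and $a$ the sign of $\gamma$, we have $|\alpha-a/q|\le q^{-2}$, and \eqref{5.1} yields $T(\alpha)\ll X^n|\gamma|^{d/4-2d}$. Now \eqref{5.2}, applied at the fraction $0/1$, shows that
\[
I(\gamma)\ll|\gamma|^{d/4-2d}+|\gamma|/X\ll|\gamma|^{-4}.\qedhere
\]
\end{proof}

By Lemma~\ref{L5.2}, the singular series and the singular integral
\[
\frS=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^qS(q,a)\qquad\text{and}\qquad\frJ=\int_\R I(\gamma)\dd\gamma
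\]
converge absolutely. For large $X$, the set $\frM(Q_0)$ is the disjoint union of the arcs $\{a/q+\gamma X^{-d}:|\gamma|\le Q_0/q\}$ with $1\le a\le q\le Q_0$ and $(a,q)=1$. The error term in \eqref{5.2} contributes $O(X^{n-d-1}Q_0^3)$ to the integral over these arcs. Completing the integrals over $\gamma$ and the sum over $q$ costs $O(X^{n-d}Q_0^{-2})$, by Lemma~\ref{L5.2}. Together with Lemma~\ref{L5.1}, this proves that
\[
N_P(X)=X^{n-d}\big(\frS\frJ+O(X^{-1/4})\big).
\]

Given the absolute convergence, the interpretation of $\calC_P=\frS\frJ$ is standard (see \cite[Sections~6 and~7]{Bir} and \cite[Section~3]{Sch}). The series $\frS$ is the absolutely convergent product of the $p$-adic densities, and by Hensel's lemma the density at $p$ is positive when $P$ has a non-singular zero in $\Z_p^n$. The integral $\frJ$ is the real density, and it is positive when $P_d$ has a non-singular zero in the interior of $\calB$. Theorem~\ref{T1.4} is now proved.

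\section{The remaining deductions}\label{S6}

Theorem~\ref{T1.3} is the case $P=F$, $m=n$, $j=0$ and $\calV=\calD(F)$ of Theorem~\ref{T1.4}.

Suppose next that $F$ is non-singular and has the shape \eqref{1.3}, with $n\ge2$. Then $R\ge n\ge2$. For $1\le t\le d-1$, every derivative of $F$ of degree $t$ is a complex linear combination of $\ell_1^t,\dots,\ell_R^t$. Rational polynomials that are linearly independent over $\Q$ remain so over $\CC$, and hence
\[
\dim\calD(F)\le(d-1)R+2\le dR.
\]
So we may apply Theorem~\ref{T1.4} with $m=n$, $\calV=\calD(F)$, $W=dR$ and $\rho(F)=n$. This gives Corollary~\ref{C1.5} and the asymptotic formula in Theorem~\ref{T1.1}.

For the Hasse principle and weak approximation, suppose that $F$ has non-trivial zeros $\bx_\infty\in\R^n$ and $\bx_p\in\Q_p^n$ for all $p$. These zeros are non-singular. We scale them so that $|\bx_\infty|<1$ and each $\bx_p$ is a primitive vector in $\Z_p^n$. Given a positive integer $H$, choose $\bb\in\Z^n$ with $\bx_p\in\bb+H\Z_p^n$ for all $p$, and put $P(\bz)=F(\bb+H\bz)$. By Taylor's formula $P$ lies in $\calD(F)$. Its leading form is $H^dF$, and it has a non-singular zero in every $\Z_p^n$. Let $\calB$ be a small box centred at $\bx_\infty$ and not containing the origin. Theorem~\ref{T1.4} shows that, for all large $X$, there is an integer point $\bz\in X\calB$ with $F(\bb+H\bz)=0$. This zero is non-trivial and is congruent to $\bx_p$ modulo $H\Z_p^n$ for every $p$. Its direction is as close as we please to that of $\bx_\infty$ when $\calB$ is small and $X$ is large. Since $H$ is arbitrary, this completes the proof of Theorem~\ref{T1.1}.

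Finally, in terms of a basis of the sublattice, the form in Corollary~\ref{C1.2} is an integral form in $n$ variables of Waring rank at most $R$. As $6^2>32$, Theorem~\ref{T1.1} applies to it.

\begin{thebibliography}{99}

\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \emph{Trigonometric sums in number theory and analysis}, Walter de Gruyter, Berlin, 2004.

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.

\bibitem{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1962), 245--263.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BP17} J. Brandes and S. T. Parsell, \emph{Simultaneous additive equations: repeated and differing degrees}, Canad. J. Math. \textbf{69} (2017), 258--283.

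\bibitem{BP21} J. Brandes and S. T. Parsell, \emph{The Hasse principle for diagonal forms restricted to lower-degree hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 2289--2314.

\bibitem{BrP} T. D. Browning and S. M. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. Reine Angew. Math. \textbf{731} (2017), 203--234.

\bibitem{BR} J. Br\"udern and O. Robert, \emph{Rational points on linear slices of diagonal hypersurfaces}, Nagoya Math. J. \textbf{218} (2015), 51--100.

\bibitem{DW} Y. Diao and L. Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.

\bibitem{GZ} S. Guo and R. Zhang, \emph{On integer solutions of Parsell--Vinogradov systems}, Invent. Math. \textbf{218} (2019), 1--81.

\bibitem{GZK} S. Guo and P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. \textbf{360} (2020), 106889.

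\bibitem{HL} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.

\bibitem{Lin} Yu. V. Linnik, \emph{On Weyl's sums}, Mat. Sbornik N.S. \textbf{12} (1943), 28--39.

\bibitem{PPW} S. T. Parsell, S. M. Prendiville and T. D. Wooley, \emph{Near-optimal mean value estimates for multidimensional Weyl sums}, Geom. Funct. Anal. \textbf{23} (2013), 1962--2024.

\bibitem{Sch} W. M. Schmidt, \emph{The density of integer points on homogeneous varieties}, Acta Math. \textbf{154} (1985), 243--296.

\bibitem{TJ} A. Theorin Johansson, \emph{On the Hasse principle for a block-diagonal form and a form of lower degree}, arXiv:2610.35639.

\bibitem{V} R. C. Vaughan, \emph{The Hardy--Littlewood method}, second ed., Cambridge University Press, Cambridge, 1997.

\bibitem{W96} T. D. Wooley, \emph{A note on simultaneous congruences}, J. Number Theory \textbf{58} (1996), 288--297.

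\bibitem{W19} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}
\end{document}
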